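\documentclass[12pt,a4paper]{article}

\usepackage[a4paper, total={7in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}

\title{Diophantine graphs are sparse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the Diophantine graph of a set of positive integers, two elements $a,b$ are adjacent when $ab+1$ is a square. Batta, Hajdu and Pongr\'acz showed that such a graph on $n$ vertices has at most $3n^2/8$ edges, and conjectured the bound $o(n^2)$. We prove unconditionally that the number of edges is $O(n^{3/2-1/38})$. The same holds with $ab+\kappa$ in place of $ab+1$, for any fixed integer $\kappa\neq0$. The proof combines the determinant method, an incidence argument and Roth's lemma.
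\end{abstract}

\section{Introduction}

Two distinct positive integers $a,b$ form a Diophantine pair if $ab+1$ is a square. Sets in which all pairs are Diophantine, such as Fermat's $\{1,3,8,120\}$, have been studied for centuries. He, Togb\'e and Ziegler \cite{HTZ} proved that they have at most four elements.

This paper concerns the number of Diophantine pairs in an arbitrary set $V$ of $n$ positive integers. Following Batta, Hajdu and Pongr\'acz \cite{BHP}, we regard these pairs as the edges of the Diophantine graph $D(V)$, and write $e(D(V))$ for their number. Dujella \cite{Du08} showed that $e(D(V))\sim\frac{6}{\pi^2}n\log n$ for $V=\{1,\dots,n\}$, and sets with more than $n(\log n)^{2\log 2-\varepsilon}$ pairs were constructed in \cite{BHP}. In the other direction, Bugeaud and Gyarmati \cite{BGy} obtained $e(D(V))\leq 0.4n^2$. Theorem 2.4 of \cite{BHP} lowers this to $3n^2/8$, and the authors conjecture that $e(D(V))=o(n^2)$.

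As explained in \cite{BHP}, the conjecture holds if and only if some complete bipartite graph $K_{t,t}$ is contained in no Diophantine graph. Gyarmati \cite{Gy} bounded $t$ logarithmically in terms of the largest vertex. Theorem 2.5 of \cite{BHP} bounds $t$ in terms of the number of prime factors of $ab(a-b)$, for two vertices $a,b$ in one class, assuming Szpiro's conjecture and the boundedness of the ranks of elliptic curves. Tsang and Yip \cite{TY} record the existence of an absolute bound as an open question.

We prove the conjecture with an exponent smaller than $3/2$. The value $3/2$ is a natural barrier: there are graphs with $\gg n^{3/2}$ edges and no $4$-cycle, so our bound cannot be obtained by excluding complete bipartite subgraphs alone. We study copies of certain trees with prescribed leaves instead.

When the vertices in each class of a bipartite Diophantine graph have nearly equal logarithms, we show that these copies lie on a hypersurface of bounded degree. Here we use the determinant method of Bombieri and Pila \cite{BP}, with a Schwarz lemma as in Laurent's interpolation determinants \cite{La}. Determinants, and the normalized roots $\sqrt{b+1/a}$ that we use, also appear in the recent work of Dujella, Kazalicki and Slijep\v{c}evi\'c \cite{DKS} on Diophantine quadruples. We then convert the hypersurfaces into an edge bound by the familiar device of cutting space into cells. When the vertices have very different sizes, we use the method of Thue, Siegel and Roth. The closest earlier results there are the anti-gap principles of Dujella \cite{Du02} and of Tsang and Yip \cite[Proposition 3.1]{TY}. They rest on a theorem of Bennett \cite{Be}, and they show that two large common neighbors of three integers cannot be too far apart. Our Lemma \ref{lem:gap} is a statement of this kind for general configurations.

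Section 2 contains the statements. The three steps just described are carried out in Sections 3, 4 and 5, and the last section discusses what remains open.

\section{Main results}

\subsection{The number of edges}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that every set $V$ of $n$ positive integers satisfies
$$
e(D(V))\leq c\,n^{28/19}=c\,n^{3/2-1/38}.
$$
More generally, for every integer $\kappa\neq 0$, the number of pairs $\{a,b\}\subseteq V$ for which $ab+\kappa$ is a square is at most $c(\kappa)\,n^{28/19}$.
\end{theorem}

No conjecture is assumed, and there is no restriction on the size of the elements of $V$.

\subsection{Forbidden subgraphs and the chromatic number}

Part i) of the following corollary answers Problem 6.5 of \cite{BHP}. It also removes both conjectures, and the dependence on $a$ and $b$, from Theorem 2.5 of that paper.

\begin{corollary}\label{cor:main}
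There is an absolute constant $t_0$ such that the following hold.
\begin{itemize}
\item[i)] No Diophantine graph contains $K_{t_0,t_0}$.
\item[ii)] No Diophantine graph contains the incidence graph of a projective plane of order at least $t_0$. Thus some bipartite graphs without $4$-cycles are contained in no Diophantine graph.
\item[iii)] A Diophantine graph on $n$ vertices has chromatic number at most $t_0n^{9/19}$.
\end{itemize}
\end{corollary}

Throughout the proofs $\kappa$ is fixed, and $a\sim b$ means that $ab+\kappa$ is a square. All constants, including those implied by $O$, $\ll$ and $\asymp$, may depend on $\kappa$. For finite sets $A,B$ of positive integers, $e(A,B)$ is the number of pairs $(a,b)\in A\times B$ with $a\sim b$. The set of neighbors of a vertex $v$ is denoted by $N(v)$.

We use repeatedly the following standard fact. If no nonempty product of $R_1,\dots,R_t$ is a square in a field of characteristic zero, then the $2^t$ products of the $\sqrt{R_i}$ are linearly independent over that field.

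\section{Proof of the algebraic relations}

We call a pair $(A,B)$ of finite sets of positive integers a \emph{block} if
$$
A\subseteq[X,XY^{\eta}],\qquad B\subseteq[Y,Y^{1+\eta}]\qquad\text{for some }1\leq X\leq Y\text{ with }Y\geq Y_0.
$$
Here $\eta\in(0,1/10)$ is a small constant and $Y_0\geq 20|\kappa|$ is a large one. They are chosen in the proofs of Lemmas \ref{lem:codeg} and \ref{lem:hyp}, and remain fixed afterwards. The first lemma shows the method in its simplest form.

\begin{lemma}\label{lem:codeg}
In a block $(A,B)$, two distinct elements of $B$ have at most four common neighbors in $A$.
\end{lemma}

\begin{proof}
Suppose that $b\neq\beta$ have five common neighbors. For each such neighbor $a$, put $r=\sqrt{ab+\kappa}$, $u=\sqrt{a\beta+\kappa}$ and
$$
w=r\sqrt{\beta}-u\sqrt b=\frac{\kappa(\beta-b)}{r\sqrt\beta+u\sqrt b}\ll X^{-1/2}Y^{\eta}.
$$
We have $w^2=2ab\beta+\kappa(b+\beta)-2ru\sqrt{b\beta}$. For the determinants whose rows correspond to the five neighbors, column operations give
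$$
2\beta\sqrt b\,|\det(1,a,u,r,ru)|=|\det(1,a,u,w,w^2)|\ll Y^{1/2+5\eta}.
$$
So the integer $\det(1,a,u,r,ru)$ is $O(Y^{-1/2})$, and it vanishes if $Y_0$ is large. Hence the five neighbors satisfy a nontrivial relation $c_0+c_1a+c_2u+c_3r+c_4ru=0$.

Now regard $a$ as a variable, and multiply together the four expressions obtained from the left-hand side by changing the signs of $r$ and $u$. The product is a polynomial in $a$ of degree at most four. It is nonzero, since $1,u,r,ru$ are linearly independent over $\R(a)$. But it has five roots, a contradiction.
\end{proof}

We shall treat in the same way a vertex $b$ that is adjacent to a fixed vertex $\alpha$ and is joined by paths of length two to three fixed vertices $\beta_1,\beta_2,\beta_3$. To measure the cancellation in the determinant, we replace the shift $\kappa$ by a variable $z$.

Let $\alpha,\beta_1,\beta_2,\beta_3$ be positive real numbers. For a point $(x,y_1,y_2,y_3)\in\R_{>0}^4$, define the power series
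\begin{equation}\label{eq:r}
r_i=\sqrt{(x^2-z/\alpha)(y_i^2-z/\beta_i)+z}=xy_i+\cdots\in\R[[z]]\qquad(i=1,2,3).
\end{equation}
Given integers $M,J\geq3$, consider the monomials
\begin{equation}\label{eq:mon}
x^j\prod_{i=1}^3y_i^{m_i}r_i^{\delta_i},\qquad j,m_i\geq0,\quad \delta_i\in\{0,1\},\quad m_i+\delta_i\leq M,\quad j+\delta_1+\delta_2+\delta_3\leq J.
\end{equation}
Let $N$ be their number. For any $N$ points of $\R_{>0}^4$, let $\Delta(z)\in\R[[z]]$ be the determinant of the values of these monomials at these points.

\begin{lemma}\label{lem:order}
The series $\Delta(z)$ is divisible by $z^\Omega$, where
$$
\Omega=3(2M+1)^2\,\frac{M(M+1)}2\left(J-\frac{M-1}3-\frac{2M}{2M+1}\right).
$$
\end{lemma}

\begin{proof}
We embed the $\R[[z]]$-module with basis \eqref{eq:mon} in a larger module whose elements still take values in $\R[[z]]$, and bound the length of the quotient by an Euler characteristic.

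First fix $i$ and omit it from the notation. Put $h=1-x^2/\beta-y^2/\alpha+z/(\alpha\beta)$, so that $r^2=x^2y^2+zh$. Then $\omega=r-xy$ and $\xi=\omega/z$ both lie in $\R[[z]]$, and they are roots of
$$
Q=\omega^2+2xy\omega-zh\qquad\text{and}\qquad Q'=z\xi^2+2xy\xi-h,
$$
respectively. Now regard $x,y,\omega,\xi$ as variables. We work on the projective line over $\R[[z]]$ with affine coordinate $x$, where $\cO(l)$ is the sheaf of functions with a pole of order at most $l$ at infinity. Put
$$
\cP_M=\bigoplus_{m+k\leq M}\cO(-k)\,y^m\omega^k,\qquad \cP'_M=\bigoplus_{m+k\leq M}\cO(-k)\,y^m\xi^k.
$$
Multiplication by $Q$ and by $Q'$ defines maps $\cP_{M-2}(-2)\to\cP_M$ and $\cP'_{M-2}(-2)\to\cP'_M$. On every fiber each map is multiplication by a nonzero polynomial, hence injective. Indeed, at finite points $Q$ contains the term $\omega^2$ and $Q'$ contains $y^2/\alpha$. At infinity, $Q/x^2$ contains $(\omega/x)^2$ and $Q'/x^2$ contains $2y(\xi/x)$. Therefore the cokernels $\cE$ and $\cF$ are vector bundles of rank $2M+1$.

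Division by the monic polynomial $Q$ shows that
$$
\cE=\bigoplus_{m\leq M}\cO\,y^m\ \oplus\bigoplus_{m\leq M-1}\cO(-1)\,y^m\omega .
$$
Thus $\cE$ has degree $-M$ on the line $z=0$. So does $\cF$, since the two resolutions have isomorphic terms.

The substitution $\omega=z\xi$ takes $Q$ to $zQ'$. It induces a map $\cE\to\cF$, which is injective because it becomes an isomorphism when $z$ is inverted. The snake lemma gives an exact sequence
$$
0\to\bigoplus_{m+k\leq M-2}\cO(-k-2)/z^{k+1}\to\bigoplus_{m+k\leq M}\cO(-k)/z^k\to\cF/\cE\to0.
$$
Write $\chi=\dim_\R H^0-\dim_\R H^1$. If a vector bundle $\cG$ has rank $g$ and has degree $g\tau$ on the line $z=0$, then $\chi(\cG(l)/z^k)=kg(l+\tau+1)$ by the Riemann--Roch theorem. Hence, with $J'=J+\tau$,
\begin{equation}\label{eq:chi}
\begin{split}
\chi\big((\cF/\cE)\otimes\cG(J)\big)&=g\sum_{k=1}^Mk\big((M-k+1)(J'-k+1)-(M-k)(J'-k)\big)\\
&=g\,\frac{M(M+1)}2\left(J+\tau-\frac{M-1}3\right).
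\end{split}
\end{equation}

We restore the index $i$, and put $\mathbf E=\cE_1\otimes\cE_2\otimes\cE_3(J)$ and $\mathbf F=\cF_1\otimes\cF_2\otimes\cF_3(J)$. Replacing the factors one at a time, we obtain a filtration of $\mathbf F/\mathbf E$ with three quotients of the form $(\cF_i/\cE_i)\otimes\cG(J)$. In each of them $g=(2M+1)^2$ and $\tau=-2M/(2M+1)$. So \eqref{eq:chi} gives $\chi(\mathbf F/\mathbf E)=\Omega$.

The bundle $\mathbf E$ is a sum of line bundles $\cO(l)$ with $l\geq0$. Thus $H^1(\mathbf E)=0$, and $H^0(\mathbf E)$ is free over $\R[[z]]$ on the monomials \eqref{eq:mon} with $\omega_i$ in place of $r_i$. The substitution $r_i=\omega_i+xy_i$ is unitriangular, so the monomials \eqref{eq:mon} also form a basis. The module $H^0(\mathbf F)$ is finitely generated and torsion-free, hence free, and
$$
\dim_\R H^0(\mathbf F)/H^0(\mathbf E)=\dim_\R H^0(\mathbf F/\mathbf E)\geq\Omega .
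$$
This dimension is finite. So the matrix expressing \eqref{eq:mon} in a basis of $H^0(\mathbf F)$ is square, and its determinant is divisible by $z^\Omega$.

Finally, on the affine line an element of $H^0(\mathbf F)$ is a polynomial in $x,y_i,\xi_i$ over $\R[[z]]$, taken modulo the $Q_i'$. Its value at each of our $N$ points therefore lies in $\R[[z]]$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:hyp}
Let $(A,B)$ be a block, let $\alpha\in A$ and let $\beta_1,\beta_2,\beta_3\in B$. Then there is a nonzero real polynomial of degree $O(1)$ that vanishes at every $(b,a_1,a_2,a_3)\in B\times A^3$ with
$$
\alpha\sim b,\qquad b\sim a_i\sim\beta_i\quad(i=1,2,3).
$$
\end{lemma}

\begin{proof}
Let $M$ be a large even integer, and put $J=3M/2$ and $\eta=1/M$. Let $S_1$ and $S_2$ be the sums of $j+\sum_i\delta_i$ and of $\sum_i(m_i+\delta_i)$, respectively, over the monomials \eqref{eq:mon}. Then $N=12M^4+O(M^3)$ and
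\begin{equation}\label{eq:sums}
S_1=9M^5+O(M^4),\qquad S_2=18M^5+O(M^4),\qquad\Omega=7M^5+O(M^4).
\end{equation}
To a quadruple as in the statement we attach the point with coordinates
$$
x=\sqrt{b+\kappa/\alpha},\qquad y_i=\sqrt{a_i+\kappa/\beta_i}.
$$
Take any $N$ quadruples and form $\Delta(z)$. We claim that $\Delta(\kappa)=0$.

Since $x^2\geq Y/2$ and $y_i^2\geq X/2$, for $|z|\leq XY/20$ the radicand in \eqref{eq:r} differs from $x^2y_i^2$ by at most $x^2y_i^2/2$. So $r_i$ is holomorphic on this disc, and $|r_i|\leq2xy_i$ there. By Lemma \ref{lem:order} and the Schwarz lemma,
$$
|\Delta(\kappa)|\ll_M(XY)^{-\Omega}\,Y^{(1+\eta)S_1/2}\,(XY^\eta)^{S_2/2}.
$$
Using \eqref{eq:sums} and $1\leq X\leq Y$, we obtain
\begin{equation}\label{eq:small}
|\Delta(\kappa)|\ll_M X^{2M^5}Y^{-5M^5/2+O(M^4)}\leq Y^{-M^5/2+O(M^4)}.
\end{equation}

At $z=\kappa$ each $r_i=\sqrt{a_ib+\kappa}$ is an integer, and so are $x\sqrt\alpha$ and $y_i\sqrt{\beta_i}$. The family \eqref{eq:mon} is closed under lowering $j$ or $m_i$. Since $\alpha$ and the $\beta_i$ are the same in all rows, unitriangular column operations replace $x^{2l}$ and $x^{2l+1}$ by $b^l$ and $b^lx$. They likewise replace $y_i^{2l}$ and $y_i^{2l+1}$ by $a_i^l$ and $a_i^ly_i$. After this, each column becomes integral when multiplied by a suitable number not exceeding $\sqrt{\alpha\beta_1\beta_2\beta_3}\leq Y^3$. Hence $\Delta(\kappa)=0$ or $|\Delta(\kappa)|\geq Y^{-3N}$. The second alternative contradicts \eqref{eq:small} if first $M$ and then $Y_0$ are chosen large enough. This proves the claim.

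Consequently, some nontrivial real linear combination of the monomials \eqref{eq:mon}, with $z=\kappa$, vanishes at all the points attached to our quadruples. Now regard $x,y_1,y_2,y_3$ as variables. The $i$th radicand is a square-free quadratic polynomial in $y_i$ over $\R(x)$, so the eight products of the $r_i$ are linearly independent over $\R(x,y_1,y_2,y_3)$. Multiplying the combination by its conjugates under $r_i\mapsto\pm r_i$ thus gives a nonzero polynomial in $x,y_1,y_2,y_3$. Taking the product over all sign changes of these four variables gives a nonzero polynomial of bounded degree in their squares, that is, in $b,a_1,a_2,a_3$.
\end{proof}

\section{Proof of the upper bound in a block}

In this section we prove the following special case of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:block}
Every block satisfies $e(A,B)\ll(|A|+|B|)^{28/19}$.
\end{proposition}

The hypersurfaces in Lemma \ref{lem:hyp} may contain many points unrelated to $\alpha$, so incidence theorems such as those of \cite{FPSSZ} do not apply directly. We use five paths instead of three. The resulting configurations have six coordinates but lie on a variety of dimension three, so they occupy few boxes of a grid. We then remove the paths one at a time, and each removal forces a stronger concentration.

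We need the following theorem of Basu, Pollack and Roy \cite{BPR}. Let $W\subseteq\R^l$ be a real algebraic set of dimension at most $r$, defined by polynomials of degree at most $D$. Then any $k\geq 1$ polynomials of degree at most $D$ realize $O_{l,D}(k^r)$ sign patterns on $W$.

\begin{lemma}\label{lem:grid}
Let $(A,B)$ be a block, let $\alpha\in A$ and let $\beta_1,\dots,\beta_5\in B$. On each coordinate axis of $\R^6$ choose at most $k$ disjoint intervals. Then only $O(k^3)$ of the resulting boxes contain a tuple $(b,a_1,\dots,a_5)\in B\times A^5$ with
$$
\alpha\sim b,\qquad b\sim a_i\sim\beta_i,\qquad b\neq\beta_i\qquad(i=1,\dots,5).
$$
\end{lemma}

\begin{proof}
For each of the ten triples of indices, Lemma \ref{lem:hyp} gives a polynomial in $b$ and the three corresponding $a_i$. Remove from these polynomials all factors $b-b_0$ with $b_0\in\R$. Only $O(1)$ values $b_0$ occur, and each of them belongs to at most $4^5$ tuples by Lemma \ref{lem:codeg}.

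All other tuples lie on the common zero set $W$ of the ten reduced polynomials. None of these polynomials vanishes identically when $b$ is fixed. So no fiber of $W$ over a value of $b$ has a projection to three coordinates with nonempty interior. Thus every fiber has dimension at most two, and $\dim W\leq3$. Now apply the theorem above to the $O(k)$ linear polynomials given by the endpoints of the intervals.
\end{proof}

It will be convenient to split vertices. Consider a finite bipartite graph whose two kinds of vertices are called \emph{points} and \emph{lines}. We call it \emph{admissible} if, for some block $(A,B)$, its points are labelled by elements of $B$ and its lines by elements of $A$ in such a way that the labels of every edge satisfy $a\sim b$, and distinct edges have distinct pairs of labels.

In an admissible graph the neighbors of a vertex have distinct labels. Two distinct points have at most four common neighbors, by Lemma \ref{lem:codeg}; if their labels are equal, they have none. Admissibility is preserved by taking subgraphs. It is also preserved by splitting a vertex into several vertices with the same label and distributing its edges among them.

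For $\rho\geq1$ consider the following statement.
\begin{itemize}
\item[$(E_\rho)$] Let $2\leq\lambda\leq d$ be integers. A nonempty admissible graph in which all points have degree at least $d$ and all lines have degree at least $\lambda$ has $\gg d^2\lambda^\rho$ edges.
\end{itemize}
The statement $(E_1)$ is true, because there are at least $d(\lambda-1)/4$ points at distance two from any given point.

\begin{lemma}\label{lem:exp}
The statement $(E_{10/9})$ is true.
\end{lemma}

\begin{proof}
We show that $(E_\rho)$ implies $(E_{\rho'})$ in each of the two cases
$$
(\rho,\rho',\theta)=\left(1,\tfrac{12}{11},\tfrac2{11}\right),\qquad(\rho,\rho',\theta)=\left(\tfrac{12}{11},\tfrac{10}9,\tfrac4{27}\right).
$$
Put $s_0=0$ and $s_{j+1}=1+\rho s_j$. In the first case $s_j=j$. In the second, $s_5<6$ and $s_6>15/2$. So in both cases
\begin{equation}\label{eq:param}
3\theta+5\rho'=6,\qquad\theta s_5<1,\qquad\theta s_6\geq\rho'.
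\end{equation}

By $(E_1)$ we may assume that $\lambda$ is large. After splitting vertices, we may assume that the degrees of the points lie in $[d,2d)$ and those of the lines in $[\lambda,2\lambda)$. Let $m$ be the number of points. It suffices to derive a contradiction from
\begin{equation}\label{eq:few}
m\leq\varepsilon d\lambda^{\rho'},
\end{equation}
where $\varepsilon>0$ is a sufficiently small constant. The other constants below do not depend on $\varepsilon$.

Put $k=\lceil\lambda^\theta\rceil$, so that $k\leq d\leq m$. Order the points by their labels, breaking ties arbitrarily, and cut them into $k$ consecutive segments of size at most $2m/k$. For each point $\beta$, order $N(\beta)$ by labels and cut it into $k$ consecutive segments of size at most $3d/k$.

Choose an edge $(\alpha,b)$ uniformly at random, where $\alpha$ is a line and $b$ is a point. Then, independently for $i=1,\dots,5$, choose $a_i$ uniformly from $N(b)$ and $\beta_i$ uniformly from $N(a_i)\setminus\{b\}$. Let $I_0$ be the segment containing $b$, and let $I_i$ be the segment of $N(\beta_i)$ containing $a_i$. Put
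$$
U_j=(I_0;\beta_1,I_1;\dots;\beta_j,I_j)\qquad(0\leq j\leq5).
$$
For a possible value $u$ of $U_j$, let $P(u)$ be the set of values of $b$ compatible with it. These are the points of $I_0$ which, for each $1\leq i\leq j$, differ from $\beta_i$ and have a neighbor in $I_i$. Such a point has between one and four neighbors in $I_i$, whence
\begin{equation}\label{eq:unif}
\Pr(U_j=u\mid b=p)\asymp(d\lambda)^{-j},\qquad \Pr(b=p\mid U_j=u)\asymp\frac1{|P(u)|}\qquad(p\in P(u)).
\end{equation}
Given $b$, the line $\alpha$ is uniform on $N(b)$ and independent of $U_j$.

We prove by downward induction on $j$ that there are numbers $\lambda_j\geq4$ with $\lambda_j\asymp k^{s_{5-j}}$ such that
\begin{equation}\label{eq:rich}
\Pr\big(|N(\alpha)\cap P(U_j)|<\lambda_j\big)\leq3^{-j-1}.
\end{equation}

\emph{The case $j=5$.} Take $\lambda_5=4$ and condition on $\alpha$. On each of the sets $N(\alpha)$ and $N(\beta_i)$ the labels are distinct, so the segments correspond to disjoint intervals of labels. Also, $b$ and $\beta_i$ have different labels. By Lemma \ref{lem:grid}, $U_5$ therefore takes $O(m^5k^3)$ values. By \eqref{eq:unif}, a value $u$ with $|N(\alpha)\cap P(u)|<4$ has conditional probability $O(\lambda^{-1}(d\lambda)^{-5})$. So the probability in \eqref{eq:rich} is $O(m^5k^3d^{-5}\lambda^{-6})$. This is $O(\varepsilon^5)$ by \eqref{eq:param} and \eqref{eq:few}, as required.

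\emph{The sets $P(u)$ are usually large.} Assume \eqref{eq:rich} for some $j\geq0$. Call a value $u$ of $U_j$ \emph{good} if the event in \eqref{eq:rich} has probability at most $1/2$ given $U_j=u$. Then $U_j$ is good with probability at least $1-2\cdot3^{-j-1}$.

For a good $u$, consider the subgraph induced by $P(u)$ and the lines having at least $\lambda_j$ neighbors in $P(u)$. Let $e_u$ be its number of edges. By \eqref{eq:unif}, each edge has conditional probability $O(1/(d|P(u)|))$ of being $(\alpha,b)$. So $e_u\geq c_1d|P(u)|$ for a constant $c_1>0$. The subgraph has at most $e_u/\lambda_j$ lines.

Repeatedly delete points of degree less than $c_1d/2$ and lines of degree less than $\lambda_j/2$. Fewer than $e_u$ edges are lost, so a nonempty graph remains. Since $\theta s_5<1$ and $\lambda$ is large, we have $4\leq\lambda_j\leq c_1d$, and $(E_\rho)$ applies to this graph. As $e_u\leq2d|P(u)|$, we conclude that
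\begin{equation}\label{eq:cell}
|P(u)|\gg d\lambda_j^\rho\qquad\text{for every good }u.
\end{equation}

\emph{From $j$ to $j-1$.} Let $j\geq1$ and put $\lambda_{j-1}=c_2k\lambda_j^\rho$, with a small constant $c_2>0$. Then $\lambda_{j-1}\asymp k^{s_{6-j}}$, and $\lambda_{j-1}\geq4$ for large $\lambda$. Let $u$ be good. The lines of $I_j$ that have fewer than $\lambda_{j-1}$ neighbors in $P(u)$ cover at most $3d\lambda_{j-1}/k=3c_2d\lambda_j^\rho$ points of $P(u)$. By \eqref{eq:unif} and \eqref{eq:cell}, the conditional probability that $b$ is one of these points is at most $3^{-j-1}$, if $c_2$ is small. Now $a_j\in I_j$ is adjacent to $b$, and $P(U_j)\subseteq P(U_{j-1})$. Hence
$$
\Pr\big(|N(a_j)\cap P(U_{j-1})|<\lambda_{j-1}\big)\leq2\cdot3^{-j-1}+3^{-j-1}=3^{-j}.
$$
The pairs $(a_j,U_{j-1})$ and $(\alpha,U_{j-1})$ have the same distribution. This proves \eqref{eq:rich} for $j-1$ and completes the induction.

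For $j=0$ a good value $u$ exists, and $P(u)$ is a single segment. So \eqref{eq:cell} gives $2m/k\gg d\lambda_0^\rho$, that is, $m\gg dk^{s_6}\geq d\lambda^{\rho'}$. This contradicts \eqref{eq:few} for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Put $n=|A|+|B|$ and $d=\lceil e(A,B)/n\rceil$. We may assume that $d\geq2$. The bipartite graph between $A$ and $B$ has a nonempty subgraph of minimum degree at least $d$. Lemma \ref{lem:exp} with $\lambda=d$ gives $nd\geq e(A,B)\gg d^{28/9}$. Hence $d\ll n^{9/19}$.
\end{proof}

\section{Proof of the upper bound for arbitrary sets}

The elements of $V$ may be spread over many different scales, so we cannot simply add up the bounds for the blocks. We first exclude certain configurations that involve several scales.

\subsection{Configurations with large gaps}

The \emph{index} of a holomorphic function $f$ at a point $\zeta$, with respect to $(d_1,\dots,d_s)$, is the least value of $\sum\mu_i/d_i$ over the multi-indices $\mu$ with $\partial^\mu f(\zeta)\neq0$. We use three classical tools.
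\begin{itemize}
\item \emph{Siegel's lemma} \cite[Section 2.9]{BG}. A system of at most $N/2$ homogeneous linear equations in $N$ unknowns, with integer coefficients bounded by $U\geq1$, has a nonzero integer solution bounded by $NU$.
\item \emph{Generalized Wronskians} (see \cite{BD}). If $f_1,\dots,f_R\in\R[[z_1,\dots,z_s]]$ are linearly independent over $\R$, then $\det(\partial^{\nu_h}f_l)_{h,l}\neq0$ for some multi-indices with $|\nu_h|<R$.
\item \emph{Roth's lemma} \cite[Lemma 6.3.7]{BG}. Let $0\neq P\in\Z[z_1,\dots,z_s]$ have degree at most $d_i$ in $z_i$ and coefficients bounded by $\exp(h)$. Let $d_i,q_i$ be positive integers and $0<\sigma\leq1/2$. Suppose that $d_{i+1}\leq\sigma d_i$ for $i<s$, and that $d_i\log q_i\geq\sigma^{-1}(h+4sd_1)$ for all $i$. Then the index of $P$ at $(1/q_1,\dots,1/q_s)$ with respect to $(d_1,\dots,d_s)$ is at most $2s\sigma^{1/2^{s-1}}$.
\end{itemize}

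\begin{lemma}\label{lem:gap}
Let $\Gamma$ be a loopless multigraph on $\{1,\dots,m\}$ whose edge set $E$ satisfies $|E|\geq5m/2+3$, and let $1\leq s\leq m$. If $C$ is large enough in terms of $\Gamma$ and $\kappa$, and $H\geq2$, then there are no positive integers $b_1,\dots,b_m$ and $a_e\leq H$ $(e\in E)$ with the following properties:
\begin{itemize}
\item[i)] $a_e\sim b_i$ whenever $i$ is an endpoint of $e$;
\item[ii)] $b_1\geq H^C$, and $b_{i+1}\geq b_i^C$ for $1\leq i\leq\min(s,m-1)$;
\item[iii)] $b_{s+1}\leq b_i\leq b_{s+1}^2$ for $s<i\leq m$;
\item[iv)] every edge $e$ has an endpoint $i\leq s$ such that $a_e\neq a_{e'}$ for all other edges $e'$ at $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that such integers exist. Implied constants in this proof may depend on $\Gamma$. We choose first a small $\varepsilon>0$, then a large integer $D\geq m$, and finally a large $C$. Put
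$$
K=4|\kappa|\prod_{e\in E}a_e,\quad q_i=Kb_i,\quad\zeta_i=\frac1{q_i},\quad L=D\max_i\log q_i,\quad D_i=\left\lceil\frac L{\log q_i}\right\rceil.
$$
We have $D\leq D_i\leq D_1$ and $\log K\ll\log H$. So ii) and iii) give
\begin{equation}\label{eq:degrees}
D_1\log K\ll\frac LC,\qquad\frac{D_{i+1}}{D_i}\ll\frac1C\quad(i\leq\min(s,m-1)),\qquad D_i\leq2D\quad(i>s).
\end{equation}
We split the variables $z=(z_1,\dots,z_m)$ as $(z',z'')$ with $z'=(z_1,\dots,z_s)$, and do the same for points and multi-indices. If $s=m$, then $z''$ is empty.

\emph{The auxiliary function.} For $i\in e$ and $T\subseteq E$ put
$$
\ell_{e,i}=1+\frac{\kappa K}{a_e}z_i,\qquad g_T=\prod_{e\in T}\prod_{i\in e}\sqrt{\ell_{e,i}}.
$$
Since $4\mid K/a_e$, the Taylor series of $g_T$ at the origin has integer coefficients. The coefficient of $z^\nu$ is bounded by $K^{O(|\nu|)}$, and the series converges near $\zeta$. By iv), the functions $g_T(z',\zeta'')$ are linearly independent over $\R(z')$.

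Let $\mathcal T$ be the family of those $T$ in which every vertex has even degree. Then
$$
|\mathcal T|\geq2^{|E|-m+1}\geq2\exp(m+2).
$$
We have $\ell_{e,i}(\zeta)=(a_eb_i+\kappa)/(a_eb_i)$. Hence, by i), for $T\in\mathcal T$ the number $g_T(\zeta)$ is rational, with denominator dividing $\prod_iq_i^{|E|}$.

We look for polynomials $P_T\in\Z[z]$, not all zero and of degree less than $D_i$ in $z_i$, such that
$$
F=\sum_{T\in\mathcal T}P_Tg_T=\sum_\nu c_\nu z^\nu\qquad\text{has }c_\nu=0\text{ whenever }\sum_i\frac{\nu_i}{D_i}<m+1.
$$
There are $|\mathcal T|\prod D_i$ unknowns. Comparison with the volume of a simplex shows that the number of equations is at most $\frac{(m+2)^m}{m!}\prod D_i\leq\exp(m+2)\prod D_i$. By Siegel's lemma, there is a solution whose coefficients are bounded by $K^{O(D_1)}$. For this solution $|c_\nu|\leq K^{O(D_1+|\nu|)}$.

\emph{A nonzero derivative.} Choose $\mu''$ with $|\mu''|$ minimal such that some $\partial^{\mu''}P_T(z',\zeta'')$ is not the zero polynomial. By minimality,
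\begin{equation}\label{eq:G}
G(z'):=\partial^{\mu''}F(z',\zeta'')=\sum_{T\in\mathcal T}\big(\partial^{\mu''}P_T\big)(z',\zeta'')\,g_T(z',\zeta''),
\end{equation}
and $G\neq0$ by the linear independence noted above. The function $G$ is a real linear combination of the functions $p(z')g_T(z',0)$, where $p$ runs over the coefficients of $P_T$ as a polynomial in $z''$. Among these functions choose a basis $f_1,\dots,f_R$ of their real span. If $s=m$, then $R\leq|\mathcal T|$. If $s<m$, then $R=O_D(1)$ and $D_s\gg C$ by \eqref{eq:degrees}. In both cases $R/D_s\leq\varepsilon$.

Let $W$ be a nonzero generalized Wronskian of $f_1,\dots,f_R$. Divide each column by its factor $g_T(z',0)$, and multiply it by $\prod_{i\leq s}\prod_{e\ni i}\ell_{e,i}^R$. These factors are holomorphic and nonzero at $\zeta'$. The result is a nonzero polynomial $W_0\in\Z[z']$. Its degree in $z_i$ is at most $cD_i$ for an integer $c=O_D(1)$, and its coefficients are bounded by $K^{O_D(D_1)}$.

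By \eqref{eq:degrees}, Roth's lemma applies to $W_0$ with $d_i=cD_i$ and $\sigma=O_D(1/C)$. So for large $C$, the index of $W$ at $\zeta'$ with respect to $(D_1,\dots,D_s)$ is at most $\varepsilon$. Replacing a suitable $f_l$ by $G$ multiplies $W$ by a nonzero constant. Expanding along that column, we see that the index of $G$ is at most $\varepsilon+R/D_s\leq2\varepsilon$. Hence there is $\mu=(\mu',\mu'')$ with
$$
\sum_{i\leq s}\frac{\mu_i}{D_i}\leq2\varepsilon,\qquad\vartheta:=\frac{\zeta^\mu}{\mu!}\,\partial^\mu F(\zeta)\neq0.
$$

\emph{A lower bound.} The operators $z^\nu\partial^\nu/\nu!$ preserve $\Z[z]$ and do not increase degrees. Moreover,
$$
\frac{\zeta_i^l}{l!}\,\Big(\partial_i^l\sqrt{\ell_{e,i}}\Big)(\zeta)=\binom{1/2}{l}\left(\frac{\kappa}{a_eb_i+\kappa}\right)^l\sqrt{\ell_{e,i}(\zeta)},\qquad 4^l\binom{1/2}l\in\Z.
$$
By \eqref{eq:G}, only derivatives in $z'$ fall on the $g_T$. So by Leibniz's rule $\vartheta$ is rational, with denominator dividing
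$$
\prod_{i=1}^mq_i^{D_i-1+|E|}\ \prod_{i\leq s}\prod_{e\ni i}\big(4(a_eb_i+\kappa)\big)^{\mu_i}.
$$
Here $(D_i-1)\log q_i\leq L$, $\log q_i\leq L/D$ and $0<4(a_eb_i+\kappa)\leq q_i^2$. Therefore
$$
\log|\vartheta|\geq-(m+O(\varepsilon))L.
$$

\emph{An upper bound.} We have $\vartheta=\sum_\nu c_\nu\binom\nu\mu\zeta^\nu$. For large $C$,
$$
|c_\nu|\binom\nu\mu\leq K^{O(D_1+|\nu|)}\leq\exp(\varepsilon L)\,\zeta^{-\varepsilon\nu},\qquad\sum_\nu\zeta^{\varepsilon\nu}\leq2^m\leq\exp(\varepsilon L).
$$
Also $\zeta^\nu\leq\exp(-(m+1)L)$ whenever $c_\nu\neq0$, since $\log q_i\geq L/D_i$. Hence
$$
\log|\vartheta|\leq2\varepsilon L-(1-2\varepsilon)(m+1)L.
$$
For small $\varepsilon$ the two bounds are incompatible.
\end{proof}

We shall use two multigraphs: two vertices joined by eight edges, and $K_{3,21}$. Both satisfy $|E|=5m/2+3$. From now on we fix $C\geq1/\eta$ such that Lemma \ref{lem:gap} holds for both of them.

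\subsection{Completion of the proof}

\begin{proposition}\label{prop:far}
Let $H\geq Y_0$, and let $A\subseteq[1,H]$ and $B\subseteq[H^C,\infty)$ be finite sets of integers with $|A|+|B|\leq n$. Then $e(A,B)\ll n^{28/19}$.
\end{proposition}

The count in the proof is of the kind used for subdivisions of complete bipartite graphs; compare \cite{CJL}.

\begin{proof}
Divide $B$ into the classes $B_t=B\cap[Z_t,Z_{t+1})$, where $Z_t=H^{C(1+\eta)^t}$ and $t\geq0$. Each pair $(A,B_t)$ is a block with $X=1$ and $Y=Z_t$. Call two elements of $B$ \emph{far} if one of them is at least the $C$th power of the other. There is a constant $w$ such that the elements not far from a given element lie in at most $w$ classes. By Lemma \ref{lem:gap} with $m=s=2$, two far elements have at most seven common neighbors in $A$.

A \emph{spider} consists of a center $b\in B$, distinct elements $a_1,\dots,a_7\in A$, and feet $\beta_1,\dots,\beta_7\in B$. We require that $b\sim a_i\sim\beta_i$ and $\beta_i<b$ for all $i$, and that $b,\beta_1,\dots,\beta_7$ are pairwise far.

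We claim that there are $O(1)$ spiders with given feet. Each center belongs to at most $7^7$ of them, so it suffices to bound the number of centers. Choose one spider for each center.

If the centers meet sufficiently many classes, then $21$ of them are pairwise far. Together with three of the feet, they give a configuration as in Lemma \ref{lem:gap} with $\Gamma=K_{3,21}$ and $s=24$. Condition iv) holds at the centers, because the $a_i$ of a spider are distinct. This is impossible.

If one class contains sufficiently many centers, then seven applications of the pigeonhole principle give $21$ of them on which each coordinate $a_i$ is either constant or injective. By Lemma \ref{lem:codeg}, at most four coordinates are constant. Take the feet belonging to three injective coordinates. With the $21$ centers, they give a configuration as in Lemma \ref{lem:gap} with $\Gamma=K_{3,21}$ and $s=3$; now iv) holds at the feet. This is also impossible, and the claim follows. In particular, there are $O(n^7)$ spiders in all.

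Call $a\in A$ \emph{concentrated} if some class contains at least $|N(a)|/(100w)$ of its neighbors in $B$. Assign each concentrated vertex to one such class, and let $A_t$ be the set of vertices assigned to $B_t$. By Proposition \ref{prop:block}, the number of edges at concentrated vertices is at most
$$
100w\sum_te(A_t,B_t)\ll\sum_t(|A_t|+|B_t|)^{28/19}\leq n^{28/19}.
$$

Write the number of remaining edges as $2nd$. We may assume that $d\geq100$. The non-concentrated vertices $a\in A$ of degree at least $d$ carry at least $nd$ edges. For each such $a$, call its $\lfloor|N(a)|/2\rfloor$ smallest neighbors \emph{lower} and the others \emph{upper}. There are at least $nd/2$ pairs $(a,b)$ in which $b$ is an upper neighbor of $a$. By convexity, there are $\gg nd^7$ ways to choose $b$ and distinct $a_1,\dots,a_7$ having $b$ as an upper neighbor.

Now choose $\beta_1,\dots,\beta_7$ in turn, with $\beta_i$ a lower neighbor of $a_i$ that is far from $b,\beta_1,\dots,\beta_{i-1}$. It is enough to avoid $7w$ classes, so the number of choices for $\beta_i$ is at least
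$$
\left\lfloor\frac{|N(a_i)|}2\right\rfloor-\frac{7|N(a_i)|}{100}\geq\frac d4.
$$
Thus there are $\gg nd^{14}$ spiders, and so $d\ll n^{3/7}$. The number of remaining edges is therefore $O(n^{10/7})$, and $10/7<28/19$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The elements of $V$ smaller than $Y_0$ belong to $O(n)$ pairs. Let $f(n)$ be the largest number of pairs $\{a,b\}$ with $a\sim b$ in a set of $n$ integers, all at least $Y_0$. Given such a set with $n\geq2$, let $A$ consist of its $\lfloor n/2\rfloor$ smallest elements, let $B$ consist of the others, and put $H=\max A$.

By Proposition \ref{prop:far}, there are $O(n^{28/19})$ edges between $A$ and $B\cap[H^C,\infty)$. The rest of $B$ is covered by $O(1)$ intervals $[Y,Y^{1+\eta}]$ with $Y\geq H$, and $A$ is covered by $O(1)$ intervals $[X,XH^\eta]$ with $1\leq X\leq H$. So the other edges between $A$ and $B$ lie in $O(1)$ blocks, to which Proposition \ref{prop:block} applies. Consequently
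$$
f(n)\leq f(\lfloor n/2\rfloor)+f(\lceil n/2\rceil)+O(n^{28/19}).
$$
Since $28/19>1$, this gives $f(n)\ll n^{28/19}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}, every subgraph on $v$ vertices of a Diophantine graph has $O(v^{28/19})$ edges. The graphs $K_{t,t}$ have $v^2/4$ edges, and the incidence graphs of projective planes have $\gg v^{3/2}$ edges. This proves i) and ii). Moreover, every subgraph of a Diophantine graph on $n$ vertices has a vertex of degree $O(n^{9/19})$, so a greedy coloring gives iii).
\end{proof}

\section{Remarks and open problems}

\noindent{\bf A remark about the exponent.}
We have not determined the true order of magnitude of $\max_{|V|=n}e(D(V))$, and we do not claim that $28/19$ is optimal. In a $d$-regular bipartite graph on $n$ vertices, the average number of quadruples in Lemma \ref{lem:hyp} has order $d^7/n^3$. So that lemma begins to carry information at about $n^{10/7}$ edges, and the difference between $10/7$ and $28/19$ is lost in Section 4. Going below $10/7$ seems to require algebraic relations for sparser configurations.

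\begin{problem}
Determine, without unproved hypotheses, the infimum of the numbers $\gamma$ such that $e(D(V))\ll|V|^\gamma$ for all $V$.
\end{problem}

\noindent{\bf A remark about forbidden subgraphs.}
The constant $t_0$ given by our argument is very large, so Corollary \ref{cor:main} says nothing about small graphs. Its part ii) suggests the following question.

\begin{problem}
Are there graphs of arbitrarily large girth that are contained in no Diophantine graph?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{On the number of cells defined by a family of polynomials on a variety}, Mathematika 43 (1996), 120--126.

\bibitem{BHP} G. Batta, L. Hajdu and A. Pongr\'acz, \emph{On Diophantine graphs}, arXiv:2410.20120.

\bibitem{Be} M. A. Bennett, \emph{On the number of solutions of simultaneous Pell equations}, J. Reine Angew. Math. 498 (1998), 173--199.

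\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{BD} A. Bostan and P. Dumas, \emph{Wronskians and linear independence}, Amer. Math. Monthly 117 (2010), 722--727.

\bibitem{BGy} Y. Bugeaud and K. Gyarmati, \emph{On generalizations of a problem of Diophantus}, Illinois J. Math. 48 (2004), 1105--1115.

\bibitem{CJL} D. Conlon, O. Janzer and J. Lee, \emph{More on the extremal number of subdivisions}, Combinatorica 41 (2021), 465--494.

\bibitem{Du02} A. Dujella, \emph{On the size of Diophantine $m$-tuples}, Math. Proc. Cambridge Philos. Soc. 132 (2002), 23--33.

\bibitem{Du08} A. Dujella, \emph{On the number of Diophantine $m$-tuples}, Ramanujan J. 15 (2008), 37--46.

\bibitem{DKS} A. Dujella, M. Kazalicki and S. Slijep\v{c}evi\'c, \emph{Determinants and the regularity of Diophantine quadruples}, arXiv:2612.32603.

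\bibitem{FPSSZ} J. Fox, J. Pach, A. Sheffer, A. Suk and J. Zahl, \emph{A semi-algebraic version of Zarankiewicz's problem}, J. Eur. Math. Soc. 19 (2017), 1785--1810.

\bibitem{Gy} K. Gyarmati, \emph{On a problem of Diophantus}, Acta Arith. 97 (2001), 53--65.

\bibitem{HTZ} B. He, A. Togb\'e and V. Ziegler, \emph{There is no Diophantine quintuple}, Trans. Amer. Math. Soc. 371 (2019), 6665--6709.

\bibitem{La} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994), 181--199.

\bibitem{TY} K. M. Tsang and C. H. Yip, \emph{Bipartite Diophantine tuples and their applications}, arXiv:2512.03441.

\end{thebibliography}

\end{document}
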